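\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}

\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\calH{\mathcal{H}}
\def\U{\mathcal{U}}
\def\bdy{\partial}
\DeclareMathOperator{\Mod}{Mod}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The action on the compression body graph is acylindrical}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the mapping class group acts acylindrically on the compression body graph, and that every subgroup with bounded orbits has a finite orbit. We also bound, in terms of the genus alone, the power needed to extend a pseudo-Anosov map over a compression body. No such bound is polynomial.

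\medskip
Subject code: 37E30, 20F65, 57M50.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g \ge 2$, with mapping class group $\Mod(S)$. The \emph{compression body graph} $\calH(S)$ of Biringer and Vlamis \cite{bv} has a vertex for each non-trivial marked compression body with upper boundary $S$. Two vertices span an edge when one contains the other. Maher and Schleimer \cite[Theorem 1.1]{ms} proved that $\calH(S)$ is Gromov hyperbolic and has infinite diameter. They also showed that the loxodromic elements are the pseudo-Anosov maps no power of which extends over a non-trivial compression body. Maher, Masai and Schleimer \cite{mms} then proved that each loxodromic element is weakly properly discontinuous, with constants depending on the element.

An action on a metric space is \emph{acylindrical} if for every $r$ there are $R$ and $N$ such that, for any two points at distance at least $R$, at most $N$ group elements move both points by at most $r$. We show:

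\begin{theorem}\label{thm:main}
The action of $\Mod(S)$ on $\calH(S)$ is acylindrical. In particular, the translation lengths of loxodromic elements are bounded below by a positive constant depending only on $g$.
\end{theorem}

Throughout, $C$ denotes an absolute constant, whose value may change from one use to the next. Our second result identifies the subgroups with bounded orbits.

\begin{theorem}\label{thm:subgroups}
Every subgroup $H$ of $\Mod(S)$ satisfies exactly one of the following.
\begin{enumerate}
\item A subgroup of $H$ of index at most $g^{Cg^3}$ extends over a single non-trivial compression body.
\item Some element of $H$ acts loxodromically on $\calH(S)$.
\end{enumerate}
\end{theorem}

Biringer, Johnson and Minsky \cite{bjm} proved that if the attracting lamination of a pseudo-Anosov map lies in the limit set of a compression body $V$, then some power of the map extends over a non-trivial subcompression body of $V$. Other proofs appear in \cite{ack} and \cite{ms}. None of these bounds the power in terms of the genus. Mullican \cite{mullican} raised the question of bounding the power, and gave examples in even genus $g$ where it equals $g/2$. Say that a compression body is \emph{minimal for} an ending lamination $\lambda$ if its limit set contains $\lambda$, and this fails for all of its proper subcompression bodies.

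\begin{theorem}\label{thm:power}
At most $g^{Cg^3}$ compression bodies are minimal for any given ending lamination. If the attracting lamination of a pseudo-Anosov map $f$ lies in the limit set of $V$, then $f^n$ extends over a non-trivial subcompression body of $V$ for some $1 \le n \le g^{Cg^2}$.
\end{theorem}

Neither bound can be made polynomial. Let $\ell(q)$ be the largest order of a permutation of $q$ objects. Landau \cite{landau} showed that $\log \ell(q) \sim \sqrt{q \log q}$.

\begin{theorem}\label{thm:lower}
Let $g \ge 3$ and $q = \lfloor (g-1)/2 \rfloor$. There is a pseudo-Anosov map $f$ and a handlebody $V$ such that $f^{\ell(q)}$ extends over $V$, but no smaller positive power extends over any non-trivial subcompression body of $V$. At least $2^q$ compression bodies are minimal for the attracting lamination of $f$.
\end{theorem}

So the optimal bounds in Theorem \ref{thm:power} both have the form $\exp(g^{\Theta(1)})$. We do not determine the exponents.

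The upper bounds, and Theorem \ref{thm:main}, come from a uniform version of the stability theorem of \cite[Theorem 4.2]{ms}. The finiteness statement behind that theorem, \cite[Lemma 4.3]{ms}, has a constant which depends on the two curves involved, through a distance in the marking graph. In Theorem \ref{thm:stability} this dependence is removed.

\section{Outline}

The graph $\calH(S)$ is quasi-isometric to the curve complex with all disc sets coned off. Bowditch \cite{bowditch} proved that the action on the curve complex is acylindrical. To carry this over, we must control the disc sets which run along a given geodesic $[a,b]$. There may be infinitely many. We show that each of them has a meridian on a list of curves whose length depends only on the genus.

The list is built in Section \ref{section:finding}. We first find a curve, with boundedly many possibilities, which some meridian crosses at most four times. We then grow a subsurface $Z$, starting from this curve, on which we know some meridian up to boundedly many possibilities. We may add to $Z$ any arc of a meridian near $b$ which our meridian misses. Surgery eventually produces such an arc, but the number of surgeries needed is unbounded. The main point is that long runs of surgeries either keep the meridian within a bounded list on $Z$, or take place in an interval bundle. In the second case we can jump to the end of the run in one step.

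In Section \ref{section:stability} we show that two given curves bound discs in only boundedly many minimal compression bodies. Together with the list, this gives uniform stability. In Section \ref{section:acyl} we deduce that if a disc set follows the axis of a pseudo-Anosov map for a definite number of periods, then a bounded power of the map extends. This yields Theorem \ref{thm:main}. Section \ref{section:applications} proves Theorems \ref{thm:subgroups} and \ref{thm:power}, and Section \ref{section:lower} proves Theorem \ref{thm:lower}.

Several ingredients come from earlier work. The counting of arcs in Lemma \ref{lem:arcs}, and its use in Lemma \ref{lem:first}, follow Webb's treatment of tight geodesics \cite{webb}. Interval bundles play a similar part in the work of Masur and Schleimer on the disc complex \cite{masur-schleimer}. The qualitative form of Proposition \ref{prop:two} is due to Casson and Long \cite{cl}. The pigeonhole argument in Proposition \ref{prop:periodic} resembles the one used for symmetric curve sets in \cite[Section 3.1]{mms}. The idea of permuting compression bodies in Section \ref{section:lower} is Mullican's \cite{mullican}.

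\section{Preliminaries}

\subsection{The curve complex}

A \emph{curve} is an essential simple closed curve, usually taken up to isotopy. We write $d$ for the metric on the one-skeleton $\C(S)$ of the curve complex. It is $\delta$-hyperbolic \cite{mm1}, with $\delta$ independent of $g$, see \cite{ps}. Two curves are at distance at least three exactly when they fill $S$. Intersecting curves satisfy $d(x,y) \le 2 \log_2 i(x,y) + 2$. The boundary $\bdy \C(S)$ is the space of ending laminations \cite{klarreich}, and its points are joined to vertices, and to each other, by geodesics \cite{minsky}. The action of $\Mod(S)$ on $\C(S)$ is acylindrical \cite[Theorem 1.3]{bowditch}.

The loxodromic elements for this action are the pseudo-Anosov maps. Their translation lengths $\tau(f)$ are bounded below in terms of $g$ \cite{mm1}. An \emph{axis} for $f$ is a geodesic $\gamma$ from its repelling point to its attracting point. By hyperbolicity there is an absolute constant $\kappa$ with
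\[ d\big(f^j \gamma(t), \gamma(t + j\tau(f))\big) \le \kappa \quad \text{for all } j \text{ and } t. \]

For a curve $p$, let $T_p$ be the Dehn twist and let $d_p$ be the distance between projections to the annular curve complex of $p$ \cite[Section 2.4]{mm2}. Up to a bounded error, $d_p(x,y)$ is the intersection number of any two lifts of $x$ and $y$ crossing the annular cover. In particular $d_p$ is coarsely Lipschitz along paths of curves which cross $p$. Also, up to a bounded error, $T_p^j$ moves projections by $|j|$, and powers of twists about curves disjoint from $p$ do not move them.

\subsection{Compression bodies and disc sets}

A multicurve $\Delta$ \emph{defines} a compression body $S[\Delta]$. To build it, attach two-handles to $S \times [0,1]$ along $\Delta \times \{0\}$ and fill any sphere boundary components with balls. We identify the upper boundary with $S$, and write $\bdy_-$ for the rest of the boundary. The body is \emph{trivial} if $\Delta$ is empty. A \emph{meridian} of $V$ is a curve bounding a disc in $V$, and the \emph{disc set} $\D(V)$ is the set of meridians. The \emph{limit set} $\Lambda(V)$ is the set of accumulation points of $\D(V)$ in $\bdy\C(S)$.

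We use the following facts from \cite[Section 2]{bv}. We have $W \subset V$ if and only if $\D(W) \subset \D(V)$, and $S[\Delta] \subset V$ if and only if $\Delta$ consists of meridians of $V$. The \emph{height} of $V$ is $2g - 1 - \sum (2g(F) - 1)$, summed over the components $F$ of $\bdy_- V$. It lies between $0$ and $2g-1$, and strictly increases under proper inclusion. A mapping class $f$ \emph{extends} over $V$ if $fV = V$.

\subsection{Surgery}

Let $\Delta$ be a multicurve. Let $\omega$ be an arc with interior disjoint from $\Delta$, whose ends meet the same side of a single component $m$ of $\Delta$. A regular neighbourhood of $m \cup \omega$ is a pair of pants. Its boundary consists of a copy of $m$ and two other loops $m_1$ and $m_2$, the \emph{surgeries} of $m$ along $\omega$. They depend only on the isotopy class of $\omega$ in $S$ cut along $\Delta$. If $\omega$ is a subarc of a curve $b$, then
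\begin{equation}\label{eq:drop}
|m_1 \cap b| + |m_2 \cap b| = |m \cap b| - 2.
\end{equation}

Suppose that $b$ and the components of $\Delta$ are meridians of $V$, and that $b$ meets $\Delta$. Consider an outermost arc of intersection in a disc bounded by $b$. It cuts off a subarc $\omega \subset b$, as above, for which both surgeries bound discs in $V$. We call such an arc a \emph{wave}. If $b$ and $\Delta$ are in minimal position then both surgeries are essential, and so are meridians.

A \emph{bicorn} of two curves $a$ and $b$ in minimal position is a simple loop made of one subarc of each. Bicorns are essential, and we count $a$ and $b$ among them. Suppose that $a$ and $b$ are meridians of $V$. Surger $a$ repeatedly along waves of $b$, always keeping a subarc of the previous subarc of $a$. This gives a path in $\C(S)$ from $a$ to $b$ whose vertices are bicorns and are meridians of $V$; see \cite{mm3} or the appendix of \cite{ms}. We call it a \emph{bicorn path}. Bicorns lie within an absolute distance of any geodesic $[a,b]$, see \cite{ps, vokes}. It follows that a bicorn path passes within an absolute distance of every vertex of $[a,b]$.

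Thus disc sets are quasi-convex, with an absolute constant \cite{mm3, vokes}. Fix a large absolute constant $k_0$, and say that $V$ \emph{tracks} a geodesic if the geodesic lies in the $k_0$-neighbourhood of $\D(V)$. Hyperbolicity gives the following.
\begin{enumerate}
\item[(T1)] If $\D(V)$ comes within $k$ of both ends of a geodesic segment, then $V$ tracks what remains after removing length $k + k_0$ from each end.
\item[(T2)] Given the nearest point projections of two meridians of $V$ to a geodesic, $V$ tracks the segment between them, with length $k_0$ removed from each end.
\item[(T3)] $V$ tracks a tail of any ray ending in $\Lambda(V)$, and all of any geodesic with both ends in $\Lambda(V)$.
\end{enumerate}

\subsection{Electrification}

A set $\U$ of non-trivial compression bodies is \emph{downwardly closed} if it contains all non-trivial subcompression bodies of its members. Form $\C_\U(S)$ from $\C(S)$ by coning off $\D(V)$, with edges of length $\frac12$, for each $V \in \U$. Write $d_\U$ for its metric. By Kapovich and Rafi \cite[Corollary 2.4]{kr}, the space $\C_\U(S)$ is hyperbolic, and geodesics of $\C(S)$ are uniformly Hausdorff close in $\C_\U(S)$ to geodesics with the same endpoints. So if $x, y, z$ lie in this order on a geodesic of $\C(S)$, then
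\begin{equation}\label{eq:reverse}
d_\U(x,y) + d_\U(y,z) \le d_\U(x,z) + C.
\end{equation}
When $\U$ consists of all non-trivial compression bodies, $\C_\U(S)$ is equivariantly quasi-isometric to $\calH(S)$, see \cite[Section 3.2]{ms}.

\subsection{Counting arcs}

Isotopies of properly embedded arcs may move their endpoints along the boundary. An \emph{arc system} is a set of disjoint, non-parallel, essential arcs. Let $X$ be a union of non-annular components of $S$ cut along a multicurve $P$. An arc system in $X$ has at most $6g-6$ arcs. For a curve $x$ in minimal position with $P$, let $A_X(x)$ be the arc system obtained from $x \cap X$ by discarding parallel copies.

\begin{lemma}\label{lem:arcs}
\leavevmode
\begin{enumerate}
\item An arc system which cuts $X$ into discs is disjoint from at most $(12g)^2$ essential arcs, and from at most $g^{Cg}$ arc systems.
\item Let $x_0, \ldots, x_j$ be a path in $\C(S)$, where each of $x_0, \ldots, x_{j-1}$ is at distance at least three from some component of $P$. Given $A_X(x_0)$, there are at most $g^{Cjg}$ possibilities for $A_X(x_j)$.
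\end{enumerate}
\end{lemma}

\begin{proof}
The complementary discs have at most $12g - 12$ sides on $\bdy X$, and an arc in one of these discs is determined by the sides containing its endpoints. This proves the first part. For $i < j$ the system $A_X(x_i)$ cuts $X$ into discs and is disjoint from $A_X(x_{i+1})$. The second part follows by induction.
\end{proof}

\section{Finding a meridian} \label{section:finding}

In this section we prove the following.

\begin{theorem}\label{thm:list}
There is a constant $\rho \le Cg$ with the following property. Let $k \ge 0$, and let $v$ be a vertex of a geodesic $[a,b]$ in $\C(S)$, at distance at least $k + 2\rho$ from both $a$ and $b$. Then there is a list of at most $g^{C(k+1)g^2}$ curves, all within $\rho$ of $v$, such that every compression body whose disc set comes within $k$ of both $a$ and $b$ has a meridian on the list.
\end{theorem}

Fix $a, b, v$ and $k$. Throughout this section $V$ is a compression body with meridians $a'$ and $b'$, where $d(a,a') \le k$ and $d(b,b') \le k$. We describe a sequence of choices which ends at a meridian of $V$. The list will consist of all possible outcomes. An object has \emph{few possibilities} if, given the earlier choices, it lies in a set of at most $g^{C(k+1)g}$ isotopy classes which does not depend on $V$, $a'$ or $b'$. Whenever we select an object using only earlier choices, we do so by a fixed rule.

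Every curve along which we cut will lie within $\rho$ of $v$. Taking $\rho \ge 3$, such a curve fills $S$ together with any vertex of the geodesics $[a,a']$ and $[b,b']$. So, by Lemma \ref{lem:arcs}, the systems $A_X(a')$ and $A_X(b')$ have few possibilities for every $X$ that we use.

\subsection{A curve meeting a meridian at most four times}

\begin{lemma}\label{lem:first}
There is a curve $u$, with few possibilities and within an absolute distance of $v$, such that $i(u,m) \le 4$ for some meridian $m$ of $V$.
\end{lemma}

\begin{proof}
Fix a bicorn path from $a'$ to $b'$. We take $\rho > 2\delta$, so $v$ is within $2\delta$ of $[a',b']$, and hence within an absolute distance $\rho_0$ of the path. Starting with $w = v$, we either find $u$, or replace $w$ by an adjacent curve which is closer to the path. In both cases the new curve will have few possibilities. As there are at most $\rho_0$ replacements, this suffices.

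Let $X$ be $S$ cut along $w$, and let $m$ be a vertex of the path closest to $w$. Call an arc in $X$ \emph{pure} if it is isotopic to an arc of $A_X(a')$ or $A_X(b')$. Put $a'$, $b'$ and $w$ pairwise in minimal position, and draw $m$ as a bicorn. All but at most two arcs of $m \cap X$ are then pure. Removing a bigon between $m$ and $w$ deletes an inessential arc, which is not pure, and fuses its two neighbours. This does not increase the number of impure arcs. So we may assume that $m$ and $w$ are in minimal position, with at most two impure arcs. Let $A$ be the system of classes of pure arcs of $m$. It has few possibilities.

Suppose that $A$ does not cut $X$ into discs. Take a regular neighbourhood of the union of $w$ and the pure arcs of $m$. It has an essential boundary component $u$, and the isotopy classes of these components depend only on $A$. Each impure arc crosses the boundary of the neighbourhood twice, so $i(u,m) \le 4$.

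Now suppose that $A$ cuts $X$ into discs. Then $r = d(w,m) \ge 3$, and $A_X(m)$ has few possibilities by Lemma \ref{lem:arcs}. Let $w = w_0, w_1, \ldots, w_r = m$ be a geodesic. Apply Lemma \ref{lem:arcs} to the path $w_r, \ldots, w_2$. As $r \le \rho_0$, the system $A_X(w_2)$ has few possibilities. Some non-peripheral curve of $X$ misses this system, namely $w_1$. Select such a curve $w'$, using only $A_X(w_2)$. It is disjoint from both $w$ and $w_2$, so $d(w', m) \le r - 1$.
\end{proof}

\subsection{Exposing a meridian}

Let $Z \subset S$ be a compact connected subsurface, possibly an annulus, whose boundary is non-empty and consists of curves within $\rho$ of $v$. Let $Y$ be the closure of its complement. Some components of $Y$ may be annuli. Let $B$ be the arc system given by $b' \cap Z$. It cuts $Z$ into discs and has few possibilities.

The \emph{trace} of a multicurve is the isotopy class of its intersection with $Z$, when it is in minimal position with $\bdy Z$. A curve isotopic into $Z$ is said to \emph{lie in} $Z$, and is its own trace. We write $n(m)$ for the number of arcs in the trace of $m$. So $n(m) = 0$ exactly when $m$ lies in $Z$ or in $Y$.

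\begin{definition}
A multicurve $\Delta$ is \emph{taut} if $\Delta$, $b'$ and $\bdy Z$ are pairwise in minimal position, and the arcs of $\Delta \cap Z$ and $b' \cap Z$ are in minimal position in $Z$. A curve is \emph{exposed} if it has a taut position in which it misses some component of $b' \cap Y$.
\end{definition}

Taut positions exist. Begin with the three pairwise in minimal position. If the arcs in $Z$ are not in minimal position, they form a triangle with $\bdy Z$, see \cite[Section 1.2.7]{fm}. Push an innermost such triangle into $Y$, and repeat.

\begin{proposition}\label{prop:expose}
Suppose we are given the trace of a meridian $m$ of $V$, with $n(m) \le 8$. Then $V$ has a meridian $m'$, whose trace has few possibilities, which lies in $Z$ or is exposed. Furthermore $n(m') \le \max\{n(m), 2\}$.
\end{proposition}

We need two lemmas. The first describes a single surgery.

\begin{lemma}\label{lem:surgery}
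Let $\Delta$ be a taut multicurve of meridians which meets every component of $b' \cap Y$. Suppose that its trace has at most $6g$ arcs, with at most eight from each component. Let $\omega \subset b'$ be a wave with ends on a component $m$, and with surgeries $m_1$ and $m_2$. Let $c$ be the number of times that $\omega$ crosses $\bdy Z$. Let $2n_i$ be the number of times that $m_i$ crosses $\bdy Z$, before any isotopy.
\begin{enumerate}
\item We have $c \le 2$. If $c = 2$ then both ends of $\omega$ are in $Y$.
\item We have $n_1 + n_2 = n(m) + c$. Also $n(m_i) \le n_i$, with equality exactly when $m_i$ is in minimal position with $\bdy Z$.
\item Given $B$ and the trace of $\Delta$, there are at most $g^C$ possibilities for the traces of $m_1$ and $m_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The wave contains no component of $b' \cap Y$, which gives the first part. The second holds because $m_1 \cup m_2$ runs once along $m$ and twice along $\omega$.

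If $\omega \subset Y$ or $c = 2$, then $m_i \cap Z$ consists of arcs of $m \cap Z$ and at most one arc from $B$. Otherwise $\omega \cap Z$ is a component of $\beta - \Delta$, for an arc $\beta$ of $b' \cap Z$ which crosses $\Delta$. Minimal position of arcs is unique up to isotopy and the order of parallel arcs. So the pair $(\Delta \cap Z, \beta)$ is determined by the trace of $\Delta$ and the class of $\beta$ in $B$. The components of $\beta - \Delta$ are disjoint, so they fall into at most $Cg$ parallel classes. The class of $\omega \cap Z$ determines $m_i \cap Z$ up to a bounded number of choices.

Finally, $m_i$ is put in minimal position with $\bdy Z$ by a bounded number of moves. Each move deletes an inessential arc in $Z$, or joins two endpoints which are adjacent along $\bdy Z$. Each move therefore has a bounded number of outcomes.
\end{proof}

For an arc system $A$ in $Z$, let $F(A)$ be a regular neighbourhood of $A \cup \bdy Z$ in $Z$, together with all of its complementary discs. Call $A$ \emph{vertical} if it is isotopic to $\Delta \cap Z$, where $\Delta$ is a union of disjoint loops, each of which bounds a disc in $V$ and crosses $\bdy Z$ exactly twice.

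\begin{lemma}\label{lem:bundle}
Suppose that no meridian of $V$ lies in $Y$, and that $A$ is vertical. Then every arc system of $Z$ contained in $F(A)$ is vertical.
\end{lemma}

\begin{proof}
Choose disjoint discs bounded by $\Delta$. A regular neighbourhood in $V$ of these discs and $\bdy Z$ is a product $F_0 \times [0,1]$. Here $F_0 \times \{0\}$ is a neighbourhood of $A \cup \bdy Z$ in $Z$, the surface $F_0 \times \{1\}$ lies in $Y$, and $\bdy Z \times [0,1]$ is a neighbourhood of $\bdy Z$ in $S$.

Let $E$ be a complementary disc of $F_0$ in $Z$. The loop $\bdy E \times \{1\}$ bounds a disc in $V$, so by hypothesis it bounds a disc $E'$ in $Y$. Every component of $F_0 \times \{1\}$ contains an essential curve, so the interior of $E'$ misses $F_0 \times \{1\}$. As $V$ is irreducible, the sphere $E \cup (\bdy E \times [0,1]) \cup E'$ bounds a ball, and the product structure extends over this ball. We obtain an embedding of $F(A) \times [0,1]$ in $V$. An arc $\alpha$ of $F(A)$ with ends on $\bdy Z$ now gives the required disc $\alpha \times [0,1]$.
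\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:expose}]
We allow the components of $\bdy Z$ as outcomes, and so may assume that none of them is a meridian. We stop as soon as we reach a meridian which is exposed or lies in $Z$. At each surgery we use Lemma \ref{lem:surgery} and its notation.

Call an essential arc of $Z$ \emph{tame} if it can be made disjoint from $B$. There are at most $(12g)^2$ tame arcs, by Lemma \ref{lem:arcs}. (If $Z$ is an annulus there is just one.) Call a meridian \emph{tame} if its trace consists of at most two arcs, all tame. This includes the meridians lying in $Y$.

\medskip
\emph{Step 1: $n(m) \ge 3$.} One surgery has $n_i \le (n(m) + 2)/2 < n(m)$. After a bounded number of surgeries we reach $n(m) \le 2$.

\medskip
\emph{Step 2: $n(m) = 2$.} One surgery has $n(m_i) \le 1$, unless $c = 2$ and $n(m_1) = n(m_2) = 2$. In that case the trace of $m_i$ consists of an arc from $B$ and one arc of the trace of $m$, and we may choose which arc to keep. We keep a tame arc if there is one. After at most two surgeries we reach a meridian which is tame or has $n \le 1$.

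\medskip
\emph{Step 3: tame meridians.} Let $j$ be $1$ or $2$, and suppose that $V$ has a tame meridian with $n \le j$. Among these choose $m$ with $i(m,b')$ least. Its trace has few possibilities simply because it is tame, so we may stop if it is exposed.

Suppose not. In taut position $m \cap Z$ misses $b'$, so a wave has both ends in $Y$. One surgery, say $m_1$, has $n_1 \le (j+2)/2$, and so $n_1 \le j$. The arcs of $m_1 \cap Z$ are tame, and $i(m_1, b') < i(m,b')$ by \eqref{eq:drop}. By the choice of $m$, the curve $m_1$ is not in minimal position with $\bdy Z$, so $n(m_1) < j$. If $j = 2$ we have reached a meridian with $n \le 1$. If $j = 1$ then $m_1$ lies in $Z$, since lying in $Y$ would contradict the choice of $m$, and we stop.

\medskip
\emph{Step 4: $n(m) \le 1$.} By Step 3 we may assume that $V$ has no tame meridian with $n \le 1$. So no meridian lies in $Y$, and the trace of $m$ is a single arc. This arc forms a vertical system.

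Suppose that we have reached a non-empty vertical system $A$. Among the arc systems $A'$ with $F(A')$ isotopic to $F(A)$, select one which minimizes the total intersection number $i(A', B)$. This selection uses only $A$ and $B$. By Lemma \ref{lem:bundle}, $A'$ is vertical. Let $\Delta$ be the corresponding union of loops.

If a component of $\Delta$ is not in minimal position with $\bdy Z$, then it is isotopic to the union of an arc of $A'$ and a subarc of $\bdy Z$. This is a meridian lying in $Z$, with at most $Cg$ possibilities, and we stop. Otherwise make $\Delta$ taut. If it misses a component of $b' \cap Y$ then its components are exposed, and we stop. If not, take a wave $\omega$, with ends on a component $m$ whose trace is $\alpha \in A'$. There are three cases.

If $\omega \subset Z$, then one surgery lies in $Z$, and we stop.

If both ends of $\omega$ are in $Y$, then one surgery either misses $Z$ or meets it in a single arc from $B$. It is not a tame meridian, so it must lie in $Z$, and we stop.

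If $c = 1$, then both surgeries cross $\bdy Z$ twice. Let $\alpha_1$ and $\alpha_2$ be their arcs in $Z$. These are essential, since $\Delta$ is taut. Replace $\alpha$ by $\alpha_1$ and $\alpha_2$, and discard parallel copies, to get a vertical system $A''$. The arcs $\alpha$, $\alpha_1$ and $\alpha_2$ cut off a disc from $Z$, so up to isotopy
\[ F(A'') = F(A' \cup \alpha_1) \supset F(A'). \]
Represent $B$ by components of $b' \cap Z$, one of which contains $\omega \cap Z$. Then $\alpha_1 \cup \alpha_2$ meets these arcs in one point fewer than $\alpha$ does. So $i(A'',B) < i(A',B)$, and therefore $F(A'')$ is not isotopic to $F(A)$. We repeat the argument with $A''$ in place of $A$.

At each repetition the complement of $F(A)$ in $Z$ is cut along an essential arc, and any resulting discs are discarded. This decreases $3|\chi|$ plus the number of annular components. So there are at most $Cg$ repetitions, each with at most $g^C$ outcomes.

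\medskip
All four steps together have few outcomes, and the bound on $n(m')$ is clear from the construction.
\end{proof}

\subsection{Enlarging the subsurface}

Suppose that $m$ is exposed, missing the arc $\beta$ of $b'$ in the component $Y_0$ of $Y$. If $Y_0$ is an annulus, set $Z' = Z \cup Y_0$. Otherwise let $Z'$ be a regular neighbourhood of $Z \cup \beta$. The boundary of $Z'$ is essential and is disjoint from $\bdy Z$. The curve $m$ crosses $\bdy Z'$ at most as often as it crosses $\bdy Z$.

\begin{lemma}\label{lem:enlarge}
Suppose that $Z$ is not an annulus, and that we are given the trace in $Z$ of an exposed curve $m$ with $n(m) \le 8$. Then $Z'$, and the trace of $m$ in $Z'$, have few possibilities.
\end{lemma}

\begin{proof}
If $Y_0$ is not an annulus then $\beta$ belongs to $A_{Y_0}(b')$. In either case, then, $Z'$ has few possibilities. Let $P$ consist of the one or two isotopy classes of components of $\bdy Z$ met by $\beta$. Cutting $Z'$ along $P$ gives $Z$ and, if $Y_0$ is not an annulus, a pair of pants. The trace of $m$ in the pair of pants has boundedly many arcs, and so has boundedly many possibilities. Hence the trace of $m$ in $Z'$ lies in one of boundedly many orbits of the group generated by the twists about $P$. It remains to control the twisting about each $p \in P$ which $m$ crosses.

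Put $m$ in a taut position missing $\beta$, and pass to the annular cover for $p$. Let $\tilde b$ be the lift of $b'$ which crosses the core at an endpoint of a lift of $\beta$. Let $\tilde m$ be any lift of $m$ which crosses the core. Follow them away from the core on either side. They do not meet along the lift of $\beta$. Nor do they meet in a component of the preimage of $Z$ with a closed boundary component. Indeed both enter such a component through that closed boundary, so a crossing would give a triangle, contrary to tautness.

What remains of $\tilde b$ is two rays. Each lies in a half-plane bounded by a lift of a component of $\bdy Z$. In such a half-plane $\tilde b$ meets $\tilde m$ at most once, as there are no bigons. So $d_p(m,b') \le C$. Every vertex of $[b,b']$ crosses $p$, and therefore
\[ d_p(m,b) \le C(k+1). \]

Two curves with the same trace in $Z'$, which cross $p$, have lifts ending in the same half-planes. So they are within $C$ of each other for $d_p$. Thus, if the traces of two of our curves $m$ differ by a product of twists about $P$, then the exponent of $T_p$ is at most $C(k+1)$ in absolute value. So each orbit contributes few possibilities.
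\end{proof}

We may now prove the main result of this section.

\begin{proof}[Proof of Theorem \ref{thm:list}]
Take $u$ from Lemma \ref{lem:first}, and apply Proposition \ref{prop:expose} to an annular neighbourhood $Z_0$ of $u$. Either $u$ is a meridian, or we obtain a meridian which crosses $\bdy Z_0$ at most eight times and misses an arc $\beta$ of $b'$ in $S - Z_0$. In the second case let $Z_1$ be the pair of pants in $S - Z_0$ which is a neighbourhood of $\beta$ and of the boundary components that it meets. The trace of the meridian in $Z_1$ has at most eight arcs. Both $Z_1$ and this trace have few possibilities.

Now apply Proposition \ref{prop:expose} and Lemma \ref{lem:enlarge} alternately, obtaining subsurfaces $Z_1 \subset Z_2 \subset \cdots$. The traces always have at most eight arcs. We stop when the meridian lies in the current subsurface, at the latest when this is $S$. At that point the trace is the meridian itself.

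Each enlargement either lowers the Euler characteristic by one or absorbs an annulus, so there are at most $3g$ of them. Each stage has few possibilities, so there are at most $g^{C(k+1)g^2}$ outcomes in all. The boundaries of consecutive subsurfaces are disjoint, and the final meridian crosses the last non-empty boundary at most sixteen times. So all of these curves lie within $3g + C$ of $v$. We take $\rho$ to be this number, with $C$ large.
\end{proof}

\section{Uniform stability} \label{section:stability}

\begin{theorem}\label{thm:stability}
For each $k \ge 0$ there are constants $L \le C(k + g)$ and $N \le g^{C(k+1)g^2}$ with the following property. For any curves $a$ and $b$ with $d(a,b) \ge L$ there is a list of at most $N$ compression bodies, whose disc sets come within $L$ of both $a$ and $b$, such that every compression body whose disc set comes within $k$ of both $a$ and $b$ contains one on the list.
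\end{theorem}

The remaining ingredient is a uniform form of the finiteness result of Casson and Long \cite[Lemma 2.2]{cl}.

\begin{proposition}\label{prop:two}
Let $W$ be a compression body, possibly trivial, and let $b$ be a curve. There is a list of at most $(6g-6)^{2g-1}$ compression bodies, each containing $W$ and having $b$ as a meridian, such that every compression body with these two properties contains one on the list.
\end{proposition}

\begin{proof}
If $b \in \D(W)$ then the list is just $W$. Otherwise choose a multicurve $\Delta$ defining $W$, without parallel components, which minimizes $i(\Delta, b)$. If this number is zero then the list is just $S[\Delta \cup b]$.

If not, suppose that $V \supset W$ and $b \in \D(V)$. Take a wave $\omega \subset b$ in $V$. Form $\Delta'$ from $\Delta$ by replacing the component meeting $\omega$ with both of its surgeries. Then $W \subset S[\Delta'] \subset V$, as the old component cobounds a pair of pants with the two new ones. By \eqref{eq:drop} we have $i(\Delta', b) < i(\Delta, b)$, so $S[\Delta'] \ne W$. There are at most $6g-6$ possibilities for the class of $\omega$, and so for $\Delta'$. Repeat the argument with each $S[\Delta']$ that arises in place of $W$. The height increases each time, so there are at most $2g-1$ rounds.
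\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
We may assume that $k$ and $\rho$ are integers. Set $L = 2k + 4\rho$. Apply Theorem \ref{thm:list} at the two vertices of a geodesic $[a,b]$ at distance $k + 2\rho$ from its ends. For each curve $x$ on the first list and $y$ on the second, apply Proposition \ref{prop:two} to $S[x]$ and $y$. The union of the resulting lists has the required properties.
\end{proof}

\section{Acylindricity} \label{section:acyl}

We prove the following, which contains Theorem \ref{thm:main}.

\begin{theorem}\label{thm:acyl}
Let $\U$ be a downwardly closed set of compression bodies, preserved by a subgroup $G$ of $\Mod(S)$. Then $G$ acts acylindrically on $\C_\U(S)$. The translation lengths of loxodromic elements have a positive lower bound depending only on $g$.
\end{theorem}

We begin with the disc sets which run along an axis.

\begin{proposition}\label{prop:periodic}
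There is a constant $M$, depending only on $g$, with the following property. Let $f$ be pseudo-Anosov, and suppose that $V$ tracks a segment of an axis of $f$ of length at least $M(\tau(f) + 1)$. Then $f^n$ extends over a non-trivial subcompression body of $V$, for some $1 \le n \le g^{Cg^2}$.
\end{proposition}

\begin{proof}
Let $\gamma$ be the axis, and let $\tau = \tau(f)$. Take $L$ and $N$ from Theorem \ref{thm:stability} for the absolute constant $k = k_0 + \kappa + 1$. Suppose that $V$ tracks $\gamma[s,t]$, where $t - s \ge N\tau + L + 2$. Let $a$ and $b$ be vertices nearest to $\gamma(s)$ and $\gamma(t - N\tau)$. For $0 \le j \le N$, the disc set of $f^{-j}V$ comes within $k$ of both $a$ and $b$. So there are indices $i < j$ such that $f^{-i}V$ and $f^{-j}V$ contain the same compression body $W$ on the list for $a$ and $b$. Set $V' = f^i W \subset V$.

If $V' = V$ then $f^{-i}V \subset f^{-j}V$. These have the same height, so they are equal, and $f^{j-i}$ extends over $V$. Otherwise $V'$ is non-trivial and has smaller height than $V$. By (T1) it tracks a segment of $\gamma$ of length at least $t - s - N\tau - L'$, where $L'$ depends only on $g$. We then repeat the argument with $V'$. There are at most $2g-1$ rounds, so $M = 2g(N + L + L' + 2)$ suffices.
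\end{proof}

\begin{corollary}\label{cor:axis}
There is a constant $M'$, depending only on $g$, with the following property. Let $f$ be pseudo-Anosov with axis $\gamma$, and suppose that no positive power of $f$ extends over a member of $\U$. Then for all $s$ and $t$,
\[ |s - t| \le M' \big(\tau(f) + 1\big) \big(d_\U(\gamma(s), \gamma(t)) + 1\big). \]
\end{corollary}

\begin{proof}
Let $V \in \U$. By (T2) and Proposition \ref{prop:periodic}, the nearest point projection of $\D(V)$ to $\gamma$ has diameter at most $M(\tau(f) + 1) + 2k_0$. Edges of $\C(S)$ have projections of bounded diameter. Now project a geodesic of $\C_\U(S)$ from $\gamma(s)$ to $\gamma(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acyl}]
A loxodromic element $f$ satisfies the hypotheses of Corollary \ref{cor:axis}. So its translation length in $\C_\U(S)$ is at least $\tau(f)/(M'(\tau(f) + 1))$, which is bounded below in terms of $g$.

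Now fix $r$. We write $O(1)$ for a quantity bounded in terms of $r$ and $g$, and take $R$ large compared with all such quantities. It suffices to consider vertices $x$ and $y$ of $\C(S)$ with $d_\U(x,y) \ge R$. Let $E_r$ be the set of elements of $G$ which move both $x$ and $y$ by at most $r$ in $\C_\U(S)$. We must show that $|E_r| = O(1)$.

Let $\sigma$ be a geodesic of $\C(S)$ from $x$ to $y$, and set $\psi(t) = d_\U(x, \sigma(t))$. By \eqref{eq:reverse}, for $t \le t'$ we have
\[ d_\U(\sigma(t), \sigma(t')) = \psi(t') - \psi(t) + O(1). \]
Choose $t_1 < \cdots < t_9$ with $\psi(t_j) = jR/10$.

Let $f \in E_{2r}$ and $t \in [t_1, t_9]$. By \eqref{eq:reverse}, the geodesics $[x,fx]$ and $[y,fy]$ of $\C(S)$ have $d_\U$-diameter $O(1)$. So they are far from $f\sigma(t)$. By thin quadrilaterals, $f\sigma(t)$ is within $2\delta$ of a point $\sigma(t')$, and $\psi(t') = \psi(t) + O(1)$. In particular the points corresponding to $t_1$ and $t_9$ occur in this order. As $f$ is an isometry, there is a number $s(f)$ such that, for all $t \in [t_1, t_9]$,
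\begin{equation}\label{eq:shift}
d\big(f\sigma(t), \sigma(t + s(f))\big) = O(1) \quad \text{and} \quad \psi(t + s(f)) = \psi(t) + O(1).
\end{equation}
If $f, f' \in E_r$, then $h = (f')^{-1} f$ and its inverse lie in $E_{2r}$. Evaluating at $\sigma(t_5)$ gives
\[ s(h^{\pm 1}) = \pm\big(s(f) - s(f')\big) + O(1). \]

Let $s_{\max}$ be the supremum of $|s(f)|$ over $E_r$. We claim that there are constants $s_0$ and $K$, depending only on $r$ and $g$, such that for all $f, f' \in E_r$
\begin{equation}\label{eq:gap}
|s(f) - s(f')| \le s_0 \quad \text{or} \quad |s(f) - s(f')| \ge s_{\max}/K.
\end{equation}
Suppose that $|s(f) - s(f')| > s_0$, with $s_0$ large, and let $h$ be as above. For each $z \in \sigma[t_3, t_7]$, the distance $d(z, hz)$ is $|s(h)| + O(1)$, and the Gromov product of $h^{-1}z$ and $hz$ at $z$ is $O(1)$. By the local-to-global property of quasi-geodesics, $h$ is pseudo-Anosov, $\tau(h) = |s(h)| + O(1)$, and $\sigma[t_3,t_7]$ lies within $O(1)$ of an axis of $h$.

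If a power of $h$ extended over some $W \in \U$, then $W$ would track this axis by (T3). The segment $\sigma[t_3,t_7]$ would then have $d_\U$-diameter $O(1)$, which is false for large $R$. So Corollary \ref{cor:axis} applies to $h$. For any $f'' \in E_r$, the points $\sigma(t_5)$ and $\sigma(t_5 + s(f''))$ lie in $\sigma[t_3,t_7]$, and are at $d_\U$-distance $O(1)$ by \eqref{eq:shift}. The corollary gives $|s(f'')| \le O(1)(|s(h)| + 1)$. This proves \eqref{eq:gap}.

Choose a maximal subset $E'$ of $E_r$ on which the values of $s$ pairwise differ by more than $s_0$. By \eqref{eq:gap} it has at most $2K+1$ elements. For each $f \in E_r$ there is an $f' \in E'$ with $|s(f) - s(f')| \le s_0$. By \eqref{eq:shift}, the element $(f')^{-1}f$ moves both $\sigma(t_1)$ and $\sigma(t_9)$ by $O(1)$ in $\C(S)$. These points are at least $R/2$ apart. The action on $\C(S)$ is acylindrical, so for large $R$ there are $O(1)$ such elements. Thus $|E_r| = O(1)$.
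\end{proof}

Acylindricity is preserved by equivariant quasi-isometries. So Theorem \ref{thm:main} follows on taking $\U$ to be the set of all non-trivial compression bodies.

\section{Applications} \label{section:applications}

Let $\Lambda$ be a non-empty subset of $\bdy\C(S)$. A compression body is \emph{minimal for} $\Lambda$ if it is minimal, under inclusion, among those whose limit set contains $\Lambda$.

\begin{theorem}\label{thm:minimal}
At most $g^{Cg^3}$ compression bodies are minimal for $\Lambda$.
\end{theorem}

We use the following lemma.

\begin{lemma}\label{lem:grow}
Let $W$ be a compression body, possibly trivial. Let $\gamma$ be a geodesic ray whose endpoint is not in $\Lambda(W)$, and let $t \ge 0$ be an integer. There is a number $t' > t$, and a list of at most $g^{Cg^2}$ compression bodies properly containing $W$, such that every $V \supset W$ which tracks $\gamma[t,t']$ contains one on the list.
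\end{lemma}

\begin{proof}
Choose a vertex $v$ of $\gamma$, far beyond $\gamma(t)$, which is more than $\rho$ from every meridian of $W$. Choose $t'$ so that $\gamma(t')$ is a vertex far beyond $v$. Apply Theorem \ref{thm:list} with $k = k_0$. No curve on the resulting list is a meridian of $W$. Now apply Proposition \ref{prop:two} to $W$ and each of these curves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
Let $\mathcal{V}$ be a finite set of compression bodies which are minimal for $\Lambda$. We build a rooted tree of compression bodies, with the trivial one as root. A node $W$ with $\Lambda \subset \Lambda(W)$ is a leaf. At any other node, choose a ray $\gamma$ to a point of $\Lambda - \Lambda(W)$. By (T3) there is a $t$ beyond which every member of $\mathcal{V}$ tracks $\gamma$. Let the children of $W$ be the list from Lemma \ref{lem:grow}.

A member of $\mathcal{V}$ which contains $W$ also contains a child of $W$. Heights increase along the tree, so its depth is at most $2g-1$. Thus each member of $\mathcal{V}$ contains a node $W$ with $\Lambda \subset \Lambda(W)$, and is equal to it by minimality. There are at most $g^{Cg^3}$ such nodes.
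\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
The first statement is Theorem \ref{thm:minimal} for a single point. For the second, $V$ tracks a tail of an axis of $f$ by (T3), so Proposition \ref{prop:periodic} applies.
\end{proof}

We now turn to subgroups.

\begin{theorem}\label{thm:relative}
Let $H < \Mod(S)$ contain a pseudo-Anosov element and preserve a downwardly closed set $\U$. If no element of $H$ acts loxodromically on $\C_\U(S)$, then $H$ has an orbit in $\U$ of size at most $g^{Cg^3}$.
\end{theorem}

\begin{proof}
A group acting acylindrically on a hyperbolic space, without loxodromic elements, has bounded orbits \cite[Theorem 1.1]{osin}. By Theorem \ref{thm:acyl} this applies to $H$ acting on $\C_\U(S)$. Let $\Lambda_H$ be the limit set of $H$ in $\bdy\C(S)$. We first show that every $\xi \in \Lambda_H$ lies in the limit set of some member of $\U$.

Let $\gamma$ be a ray from a curve $o$ to $\xi$. Every point of $\gamma$ is uniformly close to a geodesic $[o, ho]$ with $h \in H$. So $\gamma$ is bounded in $\C_\U(S)$, by \eqref{eq:reverse}. Suppose that, for each $t$, there is a bound on those $t'$ for which some member of $\U$ tracks $\gamma[t,t']$. By (T2) and induction on the radius, every ball of $\C_\U(S)$ then has bounded nearest point projection to $\gamma$. This is absurd, as $\gamma$ lies in such a ball. So there is an integer $t$, and there are $V_i \in \U$, such that $V_i$ tracks $\gamma[t, t+i]$.

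Let $W$ have maximal height among the compression bodies contained in infinitely many of the $V_i$. If $\xi \notin \Lambda(W)$, then Lemma \ref{lem:grow} gives a larger one. So $\xi \in \Lambda(W)$. In particular $W$ is non-trivial, and so lies in $\U$.

The boundary $\bdy\C(S)$ is complete in a visual metric \cite[Section 6]{bs}, limit sets are closed, and $\U$ is countable. By Baire's theorem, the limit set of some $V \in \U$ contains a non-empty open subset $\Omega$ of $\Lambda_H$. Choose such a $V$ of least height. Attracting points of pseudo-Anosov elements of $H$ are dense in $\Lambda_H$, so there is such an element $f$ with attracting point in $\Omega$.

For any $j$, the set $\Omega \cap f^{-1}\Omega \cap \cdots \cap f^{-j}\Omega$ is non-empty and open in $\Lambda_H$. By the choice of height, each of $V, f^{-1}V, \ldots, f^{-j}V$ is minimal for it. Taking $j$ large, Theorem \ref{thm:minimal} shows that $f^n V = V$ for some $n \ge 1$. So $\Lambda(V)$ contains the repelling point of $f$. Every other point of $\Lambda_H$ is carried into $\Omega$ by a power of $f^n$. Therefore $\Lambda_H \subset \Lambda(V)$. Every translate of $V$ by $H$ is now minimal for $\Lambda_H$, and Theorem \ref{thm:minimal} bounds their number.
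\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subgroups}]
The two alternatives are clearly exclusive. If $H$ contains a pseudo-Anosov element, apply Theorem \ref{thm:relative} to the set of all non-trivial compression bodies. If not, then $H$ is finite or preserves a non-empty multicurve $\Delta$, by Ivanov \cite{ivanov}. A finite subgroup has order at most $84(g-1)$, and its trivial subgroup extends over everything. In the other case $H$ extends over $S[\Delta]$.
\end{proof}

\section{Lower bounds} \label{section:lower}

Let $g \ge 3$ and $q = \lfloor (g-1)/2 \rfloor$. We build $2^q$ handlebodies, and apply Theorem \ref{thm:relative} to the group which permutes them.

Let $x_1, x_2$ and $y_1, y_2$ be the curves of the standard genus two Heegaard diagram of the three-sphere, so that $i(x_i, y_j) = \delta_{ij}$. There are non-isotopic separating curves $z$ and $z'$, each of which bounds discs on both sides of this splitting \cite{scharlemann}. Put them in minimal position. They necessarily intersect. Remove an open disc, disjoint from all six curves, to get a surface $\Sigma$.

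Form $S$ from a sphere with holes by attaching $q$ copies $\Sigma_1, \ldots, \Sigma_q$ of $\Sigma$, and $g - 2q$ once-holed tori. There is at least one torus. Fix a non-separating curve in each torus, and call one of these curves $e$. For $\epsilon \in \{0,1\}^q$, let $V_\epsilon$ be the handlebody defined by these curves together with, in $\Sigma_j$, the curves $x_1, x_2$ if $\epsilon_j = 0$ and $y_1, y_2$ if $\epsilon_j = 1$.

Call a curve \emph{common} if it is a meridian of every $V_\epsilon$. The curve $e$ is common, as are the copies $z_j$ and $z_j'$ of $z$ and $z'$ in $\Sigma_j$. Let $H$ be the group of mapping classes which permute the $V_\epsilon$. It contains the twist about each common curve. It also contains elements realizing every permutation of the $\Sigma_j$. Let $\U$ be the set of non-trivial compression bodies contained in at least two of the $V_\epsilon$. This set is downwardly closed and is preserved by $H$.

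\begin{lemma}\label{lem:twist}
If a non-zero power of $T_p$ extends over $W$, then $p$ is disjoint from some multicurve defining $W$.
\end{lemma}

\begin{proof}
Choose a defining multicurve $\Delta$ which minimizes $i(\Delta, p)$, and suppose that a component $m$ crosses $p$. Let $T_p^n$ extend over $W$, with $n \ne 0$, so that $T_p^n(m)$ is a meridian. It can be drawn as $|n| \, i(m,p)$ parallel copies of $p$, reconnected by spanning arcs in a collar on one side of $m$. So it crosses $\Delta$ essentially, and each of its arcs in $S$ cut along $\Delta$ is isotopic to an arc of $p$. Hence a wave of $T_p^n(m)$ is isotopic to an arc of $p$. Replace a component of $\Delta$ by both of its surgeries along this arc. The result defines $W$, and meets $p$ less often by \eqref{eq:drop}. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $W$ be a non-trivial compression body with finite $H$-orbit. Then $e$, and all of the curves $z_j$ and $z_j'$, are meridians of $W$. Furthermore $W \notin \U$.
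\end{lemma}

\begin{proof}
The group $\pi_1 W$ acts on the tree dual to a system of discs defining $W$. The edge stabilizers are trivial, and no vertex is fixed by the whole group. A power of the twist about any common curve extends over $W$. So, by Lemma \ref{lem:twist}, a common curve is trivial in $\pi_1 W$ or is conjugate into the fundamental group of a component of $\bdy_- W$. Closed surface groups are freely indecomposable and not cyclic, so in either case the curve acts elliptically on the tree.

Let $p$ be a non-separating common curve, and suppose that it is non-trivial in $\pi_1 W$. Place the basepoint on $p$. Then $p$ fixes a unique vertex $o$. Let $\alpha$ be a simple loop crossing $p$ once, at the basepoint. The commutator $p \cdot \alpha p^{-1} \alpha^{-1}$ is represented by the boundary of a neighbourhood of $p \cup \alpha$, which is a common curve. Two elliptic elements with elliptic product have a common fixed point \cite[Section I.6.5]{serre}, so $\alpha o = o$. The loops $\alpha$, together with $p$, generate $\pi_1 S$. So $\pi_1 W$ fixes $o$, a contradiction. Thus every non-separating common curve is a meridian of $W$.

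This applies to $e$, and to a band sum of $e$ with $z_j$. These two cobound a pair of pants with $z_j$, so $z_j \in \D(W)$. Likewise $z_j' \in \D(W)$.

Surger $z_j$ along a wave of $z_j'$ in $W$. In the closed genus two surface, the wave is an essential arc in a once-holed torus bounded by $z_j$. So we obtain a meridian of $W$ representing a non-zero class in $H_1(\Sigma_j)$. This class cannot lie in both $\langle x_1, x_2 \rangle$ and $\langle y_1, y_2 \rangle$. So $W$ is not contained in both $V_\epsilon$ and $V_{\epsilon'}$ when $\epsilon_j \ne \epsilon'_j$. As $j$ was arbitrary, $W \notin \U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The group $H$ is infinite. If it preserved a multicurve, then $S[p]$ would have finite orbit for some curve $p$. But $S[p]$ has height at most two, whereas by Lemma \ref{lem:orbit} it would contain $S[e \cup z_1]$, which has height three. So $H$ contains a pseudo-Anosov element \cite{ivanov}. By Lemma \ref{lem:orbit} and Theorem \ref{thm:relative}, some $h \in H$ acts loxodromically on $\C_\U(S)$. Passing to a power, we may assume that $h$ fixes every $V_\epsilon$. Let $h^+$ and $h^-$ be its attracting and repelling points in $\bdy \C_\U(S)$.

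Let $\sigma \in H$ permute the $V_\epsilon$ by a permutation of coordinates of order $\ell = \ell(q)$. The action is acylindrical, so $\langle h \rangle$ has finite index in the stabilizer of $h^+$, see \cite[Section 6.1]{dgo}. Hence $T_e$ does not fix $h^+$. Replacing $\sigma$ by $\sigma T_e$ if necessary, we may assume that $\sigma h^+ \ne h^-$. Then $f = \sigma h^j$ is loxodromic on $\C_\U(S)$ for large $j$. So $f$ is pseudo-Anosov, and no positive power of $f$ extends over a member of $\U$.

Choose $\epsilon$ to equal $1$ at exactly one index in each cycle of the permutation, and set $V = V_\epsilon$. The orbit of $V$ under $f$ has exactly $\ell$ elements, so $f^\ell$ extends over $V$. Suppose that $n > 0$, and that $f^n$ extends over a non-trivial $W \subset V$. Then $W$ is contained in both $V$ and $f^n V$. As $W \notin \U$, we have $f^n V = V$, so $\ell$ divides $n$.

Finally, $f^\ell$ extends over every $V_{\epsilon'}$. So each $V_{\epsilon'}$ contains a compression body $W_{\epsilon'}$ which is minimal for the attracting lamination of $f$. By Theorem \ref{thm:minimal}, each $W_{\epsilon'}$ has finite orbit under $f$, and so does not lie in $\U$. The $2^q$ bodies $W_{\epsilon'}$ are therefore distinct.
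\end{proof}

\end{document}
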